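# The finite-energy Goursat problem and the scattering operator for the Yang–Mills–Higgs equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the characteristic initial value problem on a light cone in $\mathbb R^{1+3}$ for the conformal Yang–Mills–Higgs equations, for every compact connected gauge group and arbitrarily large $H^1$ data. Modulo gauge, the solution map is a homeomorphism from a linear space of free characteristic data onto the space of all finite-energy Cauchy data. We deduce that the wave operators are bijective at finite conformal energy, which gives a large-data scattering operator. The main tools are a local uniqueness theorem for weak solutions in an arbitrary gauge and a coercivity estimate for the nonlinear energy flux.

## 1. Introduction

Let $G$ be a compact connected group of orthogonal matrices, with an invariant inner product on $\mathfrak g$. Let $V$ be a finite-dimensional orthogonal representation and let $\lambda\ge0$. Define $j:V\times V\to\mathfrak g$ by $\langle j(\phi,\phi'),\xi\rangle=\langle \xi\phi,\phi'\rangle$. With signature $(-+++)$, $D=d+A$ and $F=dA+A\wedge A$, we study
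$$D^\mu F_{\mu\nu}=j(\phi,D_\nu\phi),\qquad D^\mu D_\mu\phi=\lambda|\phi|^2\phi. \tag{1}$$
This includes the pure Yang–Mills and massless Maxwell–Klein–Gordon (MKG) equations.

### Previous results

The Cauchy problem is globally solvable for smooth data [EM] and for finite-energy data [KM, Ke]. The general local theory of the nonlinear characteristic problem needs much more regularity [R]. At finite energy, the characteristic problem was solved for linear waves by Hörmander [Hö] and for the scalar cubic equation by Baez, Segal and Zhou [BSZ]. See [MaN] for linear Maxwell fields.

Baez [B] constructed wave operators for Yang–Mills fields of higher regularity, but could not prove the invertibility needed for the usual scattering operator; see the account in [NT]. For MKG, Nicolas and Taujanskas [NT] solved the finite-energy Cauchy problem on the Einstein cylinder, which gives the forward direction of scattering.

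The backward problem for MKG was solved by He [He] for small data and by Dai, Mei, Wei and Yang [DMWY] for large data. Dai and Yang [DY] weakened the decay assumption by allowing a singularity at the vertex of the cone. These backward results are abelian and need high regularity: [DY] uses up to six angular derivatives. They do not identify a class of radiation fields with a class of Cauchy data.

### Definitions

Write
$$\Psi=(A,\phi),\qquad U=(F,D\phi),\qquad e=\tfrac12|U|^2+\tfrac\lambda4|\phi|^4 .$$
A *weak solution* is a distributional solution with $\Psi\in L^\infty_tL^6_x$ and $U\in L^\infty_tL^2_x$ locally. It is an *energy solution* if also $\nabla_x\Psi\in L^\infty_tL^2_x$ locally. No gauge condition or energy inequality is assumed. Gauge transformations are $G$-valued maps in $W^{1,6}_{loc}$, acting by $g\cdot\Psi=(gAg^{-1}-dg\,g^{-1},g\phi)$.

The Cauchy data $\Psi[t]=(A_x,\phi,E,\pi)$, where $E_i=F_{0i}$ and $\pi=D_0\phi$, are weakly continuous in $t$ by the equations. Let $B_r$ be the ball of radius $r$ in $\mathbb R^3$, and $B=B_1$. Let $\mathcal C$ be the set of data $\mathbf d\in (H^1\times H^1\times L^2\times L^2)(B)$ satisfying the Gauss law $D^iE_i+j(\phi,\pi)=0$. Put $\mathcal G=H^2(B;G)$ and $\mathcal E(\mathbf d)=\int_Be$.

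Let $K=\{|x|<t<1\}$ and
$$\|f\|_{\mathcal Y}=\operatorname{ess\,sup}_t\big(\|f\|_{L^6(B_t)}+\|\nabla_xf\|_{L^2(B_t)}\big).$$
A *solution on $K$* is an energy solution with $\Psi\in\mathcal Y$ and $U\in L^\infty_tL^2(B_t)$. Its *characteristic data* are its pullback under $x\mapsto(|x|,x)$, defined by taking traces on each $\partial B_t$. The space of free data is the Hilbert space
$$\mathcal H=\{(a,\varphi)\in H^1(B):\ x^ia_i=0\}.$$

In polar coordinates $x=r\omega$, we regard $a$ as an $r$-dependent 1-form on the unit sphere, put $\psi=r\varphi$, and write $z=(a,\psi)$. By Hardy's inequality,
$$\|z\|_{\mathcal H}^2\simeq\int_0^1\!\!\int_{S^2}|\partial_rz|^2+r^{-2}(|\nabla_\omega z|^2+|z|^2)\,d\omega\,dr .$$
With $b=1,2$ an orthonormal angular index, define
$$\Gamma(z)=\Big(\operatorname{div}a+\int_0^r\big([a^b,\partial_ra_b]+j(\psi,\partial_r\psi)\big)dr',\ \ \operatorname{curl}a+[a_1,a_2],\ \ \nabla_\omega\psi+a\psi\Big),$$
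$$\mathcal F(z)=\int_0^1\!\!\int_{S^2}\frac{|\partial_ra|^2}2+\frac{r^2|\partial_r\varphi|^2}2+\frac{|\Gamma(z)|^2}{2r^2}+\frac{\lambda|\psi|^4}{4r^2}\,d\omega\,dr .$$

### Results

**Theorem A (Goursat problem).**

1. Every $z\in\mathcal H$ is the characteristic data of a solution $\Psi_z$ on $K$. It is unique up to gauge transformations equal to the identity on the cone.
2. Every solution on $K$ is gauge equivalent to some $\Psi_z$, and $z$ is unique up to a constant element of $G$.
3. The map $z\mapsto\Psi_z[1]$ induces a homeomorphism $\mathcal H/G\to\mathcal C/\mathcal G$, and $\mathcal E(\Psi_z[1])=\mathcal F(z)$.

For scattering, put $u=t-|x|$. Let $\mathcal H^+$ consist of the $z=(a,\psi)$ on $\mathbb R\times S^2$ with
$$\int_{u_0}^\infty\!\!\int_{S^2}\langle u\rangle^2|\partial_uz|^2+|\nabla_\omega z|^2+|z|^2\,d\omega\,du<\infty\quad\text{for every }u_0 .$$
For $\tau\in\mathbb R$, the inversion $(t,x)\mapsto(t-\tau,x)/((t-\tau)^2-|x|^2)$ preserves (1), with $\phi$ multiplied by $(t-\tau)^2-|x|^2$. We call the new coordinates *frame $\tau$*. In this frame
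$$O_\tau=\big\{t-\tau>\tfrac12+(\tfrac14+|x|^2)^{1/2}\big\}$$
becomes $K$, and the part $u\ge\tau+\frac12$ of future null infinity becomes the cone. Set $z_\tau(r,\omega)=z(\tau+\frac1{2r},\omega)$, an element of $\mathcal H$.

A global solution *has radiation field $z$* if, in every frame $\tau$, its restriction to $O_\tau$ is gauge equivalent to $\Psi_{z_\tau}$. For conformally smooth fields, $z$ is the limit of the angular part of $A$ and of $r\phi$, in the gauge $A_u=0$ at null infinity.

The conformal (Einstein) energy is
$$\mathcal E_c=\int_{t=0}\frac1{2\Omega}\Big(|F|^2+|\pi|^2+|D_x\phi+\Omega x\phi|^2+\Omega^2|\phi|^2+\frac\lambda2|\phi|^4\Big)dx,\qquad\Omega=\frac2{1+|x|^2}.$$
The corresponding flux is
$$\mathcal F^+(z)=\frac12\int_{\mathbb R\times S^2}\langle u\rangle^2|\partial_ua|^2+|\partial_u(\langle u\rangle\psi)|^2+\langle u\rangle^{-2}|\psi|^2+|\Gamma(z)|^2+\frac\lambda2|\psi|^4,$$
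where $\partial_r$ and $\int_0^r$ in $\Gamma$ are replaced by $\partial_u$ and $\int_{+\infty}^u$. Define $\mathcal H^-$ and $\mathcal F^-$ by time reflection.

**Theorem B (scattering).**

1. Every $z\in\mathcal H^+$ is the radiation field of an energy solution on $\mathbb R^{1+3}$, unique up to gauge. It satisfies $\mathcal E_c=\mathcal F^+(z)\in[0,\infty]$.
2. Constrained data in $H^1_{loc}\times L^2_{loc}(\mathbb R^3)$ with $\mathcal E_c<\infty$ generate a global energy solution, unique up to gauge. It has a radiation field in $\mathcal H^+$, unique up to $G$.

Thus both wave operators are bijective, and they define a flux-preserving bijection
$$\mathcal S:\{z\in\mathcal H^-:\mathcal F^-(z)<\infty\}/G\longrightarrow\{z\in\mathcal H^+:\mathcal F^+(z)<\infty\}/G .$$

**Theorem C (local uniqueness in any gauge).** Let $\Psi,\Psi'$ be weak solutions on $\{0\le t<T,\ |x|<R-t\}$, with the local bounds holding up to $t=0$. If $\Psi'[0]=g_0\cdot\Psi[0]$ with $g_0\in W^{1,6}_{loc}(B_R)$, then $\Psi'=g\cdot\Psi$, where $\partial_tg=gA_0-A_0'g$ and $g(0)=g_0$.

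To my knowledge, Theorem A and the bijectivity in Theorem B are new even for MKG. Theorem B(1) imposes no condition as $u\to-\infty$, so it does not restrict the charge. As $u\to+\infty$, our weight is the case $\delta=\frac12$ of the weight $\langle u\rangle^{1+2\delta}$ in [DY]. We do not treat their slower decay $0<\delta<\frac12$.

Unconditional uniqueness was known on the whole space in fixed gauges, for MKG in Coulomb gauge [MN] and for Yang–Mills in Lorenz gauge [T]. We need the local, gauge-free Theorem C because we apply it to solutions glued along the cone. Its proof uses no null structure.

## 2. Preliminaries

We use three known results.

**(S) Smooth solutions.** In temporal gauge, (1) is a semilinear symmetric hyperbolic system whose constraints propagate. So smooth constrained data on a spacelike hypersurface have a unique local development, with finite speed of propagation. Constrained data in $C_c^\infty(\mathbb R^3)$ have a global smooth development [EM].

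**(U) Uhlenbeck's theorems** [U, W]. An $H^1$ connection on a ball in $\mathbb R^3$ with $\|F\|_2\le M$ is $H^2$-gauge equivalent to one with $\|A\|_{H^1}\le C(M)$. For small $M$ one can take $C(M)\lesssim M$.

**(P) The regularized Poincaré operator** [CM, §3]. Fix $\theta\in C_c^\infty(B_{1/4})$ with integral 1. On spatial $k$-forms put
$$\mathcal Rf(x)=\int\theta(y)\,(x-y)\lrcorner\int_0^1s^{k-1}f(y+s(x-y))\,ds\,dy .$$
This is a pseudodifferential operator with symbol locally in $S^{-1}_{1,0}$ and kernel locally $O(|x-y|^{-2})$. For $\frac12\le r\le2$, the restriction $\mathcal Rf|_{B_r}$ depends only on $f|_{B_r}$, and $\mathcal R$ gains one derivative in the Sobolev spaces of $B_r$, uniformly in $r$. On 1-forms $d\mathcal R+\mathcal Rd=I$, and on functions $\mathcal Rdf=f-\int\theta f$. For 1-forms we also have $\int\theta\,\mathcal Rf=0$, by antisymmetry in $x,y$.

We use the diamagnetic inequality $|\partial|\phi||\le|D\phi|$ freely. We also use the following consequence of the identity $dg=gA-A'g$, valid when $A'=g\cdot A$.

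**(G) Limits of gauge transformations.** Suppose $\Psi_n$ and $g_n\cdot\Psi_n$ converge weakly in $L^p$, with $p$ larger than the dimension. Then $g_n$ is bounded in $W^{1,p}$, a subsequence converges uniformly, and the two limits are gauge equivalent. Spatial $H^1$ bounds on both potentials give such bounds on $dg_n$.

### A gauge compatible with finite speed of propagation

Call a connection on $I\times B_2$ *normalized* if $\mathcal RA_x=0$ and $\int\theta A_0\,dx=0$. Then (P) gives
$$A_x=\mathcal R\,d_xA_x,\qquad A_0=\mathcal R(d_xA_0-\partial_tA_x),\qquad\phi=\mathcal R\,d_x\phi+\textstyle\int\theta\phi .$$
We abbreviate this as
$$\Psi=\mathcal T(d\Psi)+m(t),\qquad d\Psi=U-q(\Psi,\Psi),\qquad m=(0,\textstyle\int\theta\phi). \tag{2}$$
Here $q$ is a constant bilinear map, and $\mathcal T$ is a spatial operator with the mapping and locality properties of $\mathcal R$.

**Lemma 1.** Let $\varepsilon$ be small, and let $A$ be a connection on $[0,2]\times B_3$ with $\|F\|_{L^\infty L^2}\le\varepsilon$. Suppose that either $\|A\|_{L^\infty L^6}\le\varepsilon$ or $A$ is smooth. Then on $[0,1]\times B_2$ it is gauge equivalent to a normalized connection of norm $O(\varepsilon)$ in $L^\infty H^1$.

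*Proof.* First let $A\in C^1_tL^6$ with $\|A_x(t)\|_6\le\varepsilon_1$, a small absolute constant. Since $e^\xi\cdot A_x+d_x\xi=\mathrm{Ad}(e^\xi)A_x+O(\xi\,d_x\xi)$, the equation
$$\xi=\mathcal R(e^\xi\cdot A_x+d_x\xi)$$
has a unique small solution in $W^{1,6}(B_2)$ by contraction. It has size $O(\varepsilon_1)$ and is $C^1$ in $t$. We have $\int\theta\xi=0$, so $\mathcal Rd_x\xi=\xi$ and $\mathcal R(e^\xi\cdot A_x)=0$.

A further transformation $h(t)$ with $\dot h=h\int\theta(e^\xi\cdot A)_0$ gives a normalized connection $\tilde A$. By (2), $\|\tilde A\|_{H^1}\lesssim\|F\|_2+\varepsilon_1\|\tilde A\|_6$. Hence $\|\tilde A\|_{H^1}\lesssim\|F\|_2$ at each time.

In the first case of the lemma, apply this to mollifications of $A$. Their curvatures are $O(\varepsilon)$ in $L^\infty L^2$ because $dA$ is. Then pass to the limit by (G).

In the second case, (U) gives a time-independent transformation making $\|A_x(0)\|_6\lesssim\varepsilon\ll\varepsilon_1$. Apply the construction while $\|A_x(t)-A_x(0)\|_6\le\varepsilon_1/2$. At the final time $t_1$ the normalized potential is again $O(\varepsilon)$, so we restart from the time-independent transformation $g(t_1)$. Such transformations preserve $\|A_x(t)-A_x(t_1)\|_6$, so finitely many steps suffice. They join continuously, since $\xi(t_1)=0$ at each restart. ∎

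Write $\Psi_n\rightsquigarrow\Psi$ if $g_n\cdot\Psi_n\rightharpoonup\Psi$ in $L^6_{loc}$ for some gauge transformations $g_n$. On each compact set the objects need only be defined for large $n$. This notion is conformally invariant, and by (G) the limit is unique up to gauge.

**Lemma 2 (compactness).** Let $\Psi_n$ be smooth solutions with $e(\Psi_n)+|\phi_n|^2$ bounded in $L^1_{loc}(O)$, where $O\subset\mathbb R^{1+3}$ is open and convex. After passing to a subsequence and changing gauge, $\Psi_n$ converges weak-$*$ locally in $L^\infty H^1$ to an energy solution. On every time slice the Cauchy data converge weakly in $H^1_{loc}\times L^2_{loc}$.

*Proof.* The local energy inequality, averaged in time, bounds $U_n$ locally in $L^\infty L^2$. The diamagnetic inequality then bounds $\phi_n$ locally in $L^\infty L^6$. The scaling $\Psi\mapsto\delta\Psi(\delta\,\cdot)$ multiplies these norms by $\delta^{1/2}$. So Lemma 1 gives gauges with uniform $L^\infty H^1$ bounds on a fixed locally finite cover by small cylinders.

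By (G), the transition functions $g^n_{kl}$ have derivatives bounded in $L^\infty H^1$, and a subsequence converges uniformly to a cocycle $g_{kl}$. We patch as in [U]. Since $O$ is contractible, there are continuous $G$-valued $h_k$ with $h_kg_{kl}=h_l$. Take close smooth approximations $\tilde h_k$, a partition of unity $\chi_k$, and the nearest-point projection $\Pi$ onto $G$. Then
$$h_l^n=\Pi\Big(\sum_k\chi_k\tilde h_kg^n_{kl}\Big)$$
is defined on any given compact set for large $n$. Equivariance of $\Pi$ gives $h_k^ng^n_{kl}=h^n_l$. We obtain a single gauge with local $L^\infty H^1$ bounds.

Locally, $\partial_t(A_x,\phi)$ is bounded in $L^\infty L^2$ and $\partial_tU$ in $L^\infty H^{-1}$. So along a subsequence $(A_x,\phi)$ converges in $C_tL^p$ for $p<6$, and $U$ converges in $C_tH^{-1}$. Every product in the equations and in the definition of $U$ passes to the limit. ∎

**Lemma 3.**

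1. Constrained data that are smooth near $\bar B$ are dense in $\mathcal C$. The same holds on any ball.
2. Such data are the restriction to $B$ of the data of a global smooth solution. For a sequence with $\int_B(e+|\phi|^2)$ bounded, these solutions can be chosen to satisfy the hypothesis of Lemma 2 on $\mathbb R^{1+3}$.

*Proof.* (1) Approximate by data that are smooth on $\bar B$. The error $f_n$ in the Gauss law tends to zero in $H^{-1}$. Solve $D^iD_i\xi_n=-f_n$ with Dirichlet conditions, using the approximate connection. The diamagnetic and Sobolev inequalities give $\|\nabla\xi\|_2\le\|D\xi\|_2+C\|A\|_3\|\xi\|_6\lesssim\|D\xi\|_2$, so $D\xi_n\to0$ in $L^2$. Replace $E_n$ by $E_n+D\xi_n$ and dilate slightly.

(2) Regard $E$ as a 2-form and $\pi$ as a 3-form. The Gauss law is then preserved by pullback under any smooth map. Let $h(r)=r$ on $[0,1]$, and for $r>1$ let $h$ oscillate between $1$ and $\frac12$ with slopes $\pm1$. Pullback by $r\omega\mapsto h(r)\omega$ gives
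$$\int_{B_R}(e+|\phi|^2)\le C_R\int_B(e+|\phi|^2).$$
For the $n$-th datum, round the corners of $h$ in $[1,n]$, changing these integrals by at most 1. Then continue $h$ smoothly to zero. Far out, $A,E,\pi$ vanish and $\phi$ is constant, so $\phi$ can be cut off without affecting the constraint. Apply (S) and the local energy inequality. ∎

## 3. Proof of Theorem C

Regard $U$ as a section of the full exterior algebra, and put $c^\mu=dx^\mu\wedge{}+\partial^\mu\lrcorner$. The matrices $M^i=-c^0c^i$ are symmetric and satisfy $M^iM^k+M^kM^i=2\delta^{ik}$. Equation (1), the Bianchi identity and $D\wedge D\phi=F\phi$ give
$$\mathcal LU:=(\partial_t+M^i\partial_i)U=Q(\Psi,U)+Q_3(\phi), \tag{3}$$
with $Q$ bilinear and $Q_3$ cubic.

Let $S_N$ be the Fourier projection to $|\xi|\le N$, where $N\ge2$. The following is a form of the logarithmic Strichartz estimate of Joly, Métivier and Rauch [JMR], who also used it to prove uniqueness.

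**Lemma 4.** Let $P$ be $\langle\nabla\rangle^{-1}$, or an operator with symbol in $S^{-1}_{1,0}$ compactly supported in $x$. On a time interval of length at most 1,
$$\|PS_NW\|_{L^2L^\infty}\lesssim\sqrt{\log N}\,\big(\|W\|_{L^\infty L^2}+\|S_N\mathcal LW\|_{L^1L^2}\big).$$

*Proof.* Free solutions have the form $\cos(t|\nabla|)f+\sin(t|\nabla|)f'$ with $\|f'\|_2=\|f\|_2$. First take $|\nabla|^{-1}$ in place of $P$, and insert a smooth cutoff equal to 1 on $|\xi|\le N$.

The kernel of $|\nabla|^{-2}\cos(t|\nabla|)$ is $(4\pi|x|)^{-1}1_{|x|>|t|}$. The $TT^*$ kernel is its mollification at scale $1/N$, and so is $O(\min(N,|t|^{-1}))$. Young's inequality in time proves the homogeneous estimate, and Duhamel's formula gives the inhomogeneous one.

This covers every multiplier bounded by $\langle\xi\rangle^{-1}$. For a general symbol, write $p(x,\xi)=\int e^{ix\eta}\hat p(\eta,\xi)\,d\eta$ with $|\hat p|\lesssim\langle\eta\rangle^{-4}\langle\xi\rangle^{-1}$, and use Minkowski's inequality. ∎

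**Step 1: a small configuration.** Suppose first that both solutions are defined on $[0,2]\times B_3$, that their defining norms are at most a small $\varepsilon$, and that their data are related on $B$ by $g_0\in W^{1,6}(B)$. Normalize both by Lemma 1. They are then $O(\varepsilon)$ in $L^\infty H^1([0,1]\times B_2)$.

The new $g_0$ is constant. Indeed, for $\tilde g=g_0-\int\theta g_0$, normalization gives $\tilde g=\mathcal R(\tilde gA_x-A'_x\tilde g)$ on $B$. Hence $\|\tilde g\|_{W^{1,6}}\lesssim\varepsilon\|\tilde g\|_\infty$, and $\tilde g=0$. After a constant transformation, the data agree on $B$.

**Step 2: a logarithmic bound.** Take $\chi,\tilde\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B$ and $\tilde\chi=1$ on $\operatorname{supp}\chi$. Put $W=\chi U$ and $P=\tilde\chi\mathcal T\tilde\chi$. By (2), $\chi\Psi-PW$ is bounded. To see this, note that $[\chi,\mathcal T]$ has kernel $O(|x-y|^{-1})$, and that $\int|\Psi(y)|^2|x-y|^{-2}dy\lesssim1$ by Hardy's inequality. Thus
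$$|\chi\Psi|\le k_N(t)+|R_N|,\qquad k_N=C+\|PS_NW\|_{L^\infty_x},\qquad R_N=P(1-S_N)W, \tag{4}$$
where
$$\|R_N\|_2\lesssim N^{-1},\qquad\|R_N\|_3\lesssim N^{-1/2},\qquad k_N\lesssim N^{1/2}.$$
We claim that, for $T\le1$,
$$\int_0^Tk_N\,dt\le\mu_N:=1+T^{1/2}\|k_N\|_{L^2(0,T)}\lesssim1+T\log N. \tag{5}$$

By (3), $|\mathcal LW|\lesssim|\chi\Psi||U|+|U|+|\phi|^3$. Use (4) at frequency $N'=N^{3/2}$, together with $\|S_N\|_{L^1\to L^2}\lesssim N^{3/2}$ for the term $|R_{N'}||U|$. This gives $\|S_N\mathcal LW\|_2\lesssim1+k_{N'}$.

Divide $[0,T]$ into $O(\mu_{N'})$ intervals, on each of which $\|S_N\mathcal LW\|_{L^1L^2}\le1$. Apply Lemma 4 on each interval and sum the squares. We get $\|k_N\|_{L^2}^2\lesssim\mu_{N'}\log N$, and so
$$\mu_N^2\le(2+CT\log N)\,\mu_{N^{3/2}}.$$
Iterate along $N_i=N^{(3/2)^i}$. Since $\mu_{N_i}\lesssim N_i^{1/2}$ and $\frac32<2$, we have $\mu_{N_i}^{2^{-i}}\to1$. Therefore
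$$\mu_N\le\prod_{i\ge0}\big[(3/2)^i(2+CT\log N)\big]^{2^{-i-1}}=\tfrac32(2+CT\log N),$$
which is (5).

**Step 3: the difference.** For $t\le T\le\frac12$ put
$$w=\Psi'-\Psi,\qquad f=U'-U,\qquad y(t)=\|f(t)\|_{H^{-1}(B_{1-t})}+|m'(t)-m(t)|.$$
By (2) and the locality of $\mathcal T$, we have $\|w\|_{L^2(B_{1-t})}\lesssim y+\varepsilon\|w\|_{L^2(B_{1-t})}$. So $\|w\|_{L^2(B_{1-t})}\lesssim y$. Since $\partial_t\phi=D_0\phi-A_0\phi$, we also have $|\partial_t(m'-m)|\lesssim y$.

Fix $t$, and let $\mathcal LX=0$ with $X(t)\in C_c^\infty(B_{1-t})$ of unit $H^1$ norm. For $s\le t$, $X(s)$ is supported in $B_{1-s}$, and
$$\langle f(t),X(t)\rangle=\int_0^t\big\langle Q(\Psi,f)+Q(w,U')+Q_3(\phi')-Q_3(\phi),X\big\rangle\,ds .$$
By Lemma 4, $\ell_N=\|S_NX\|_{L^\infty_x}$ satisfies $\|\ell_N\|_{L^2}\lesssim\sqrt{\log N}$.

Let $\Psi^\flat$ and $X^\flat$ be the pointwise projections of $\Psi$ and $X$ onto the balls of radii $k_N(s)$ and $\ell_N(s)$. These truncations do not increase gradients or supports. On $B$ we have $|\Psi-\Psi^\flat|\le|R_N|$ and $|X-X^\flat|\le|(1-S_N)X|$, so both errors are $O(N^{-1/2})$ in $L^3$.

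The product $\Psi^\flat\otimes X^\flat$ has norm $O(k_N+\ell_N)$ in $H^1_0(B_{1-s})$. We estimate the truncation errors by Hölder's inequality with exponents $2,3,6$, and obtain
$$|\langle Q(\Psi,f),X\rangle|+|\langle Q(w,U'),X\rangle|\lesssim(k_N+\ell_N)y+N^{-1/2}.$$
The cubic term is $O(y)$. With $Y(t)=\sup_{s\le t}y(s)$, it follows that
$$Y(t)\lesssim N^{-1/2}+\int_0^tk_NY\,ds+\Big(Y(t)\log N\int_0^tY\,ds\Big)^{1/2}.$$
Absorb the factor $Y(t)^{1/2}$, and apply Gronwall's inequality and (5). This gives $Y(T)\lesssim N^{-1/2+CT}$. Fix $T=T_0$ with $CT_0<\frac12$, and let $N\to\infty$. Then $w=0$ on $\{t\le T_0,\ |x|<1-t\}$. In the original gauges, the solutions are related there by a transformation with initial value $g_0$.

**Step 4: iteration.** In the general case, define $g$ for almost every $x$ by the stated ODE. On compact subdomains, scaling gives the smallness of Step 1 at a uniform scale. Every local equivalence from Step 3 solves the same ODE, and so equals $g$. Cover successive time slabs of $\{|x|\le R'-t\}$, where $R'<R$, by small truncated cones. Letting the scale tend to zero and $R'\uparrow R$ proves the theorem. ∎

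## 4. The flux

For $\frac12\le\beta\le1$ let $\Sigma_\beta=\{t=1-\beta(1-|x|),\ |x|\le1\}$. Thus $\Sigma_1$ is the cone. Let $\bar D$ be the pulled-back covariant derivative. In an orthonormal polar frame, the constraint on $\Sigma_\beta$ and the energy identity for smooth solutions read
$$r^{-2}\bar D_r(r^2F_{0r})+\bar D^b(F_{0b}+\beta F_{rb})+j(\phi,D_0\phi+\beta D_r\phi)=0, \tag{6}$$
$$\mathcal E(\Psi[1])=\int_B\big(e+\beta\langle F_{0b},F_{rb}\rangle+\beta\langle D_0\phi,D_r\phi\rangle\big)\big|_{\Sigma_\beta}dx. \tag{7}$$
Integrating $D_0\phi$ in time gives
$$\big|\,\|\phi(1)\|_{L^2(B)}-\|\phi|_{\Sigma_\beta}\|_{L^2(B)}\big|\lesssim\mathcal E(\Psi[1])^{1/2}. \tag{8}$$

For $\beta=1$, parallel transport from the vertex turns the pullback into some $z\in C^\infty([0,1]\times S^2)$ vanishing at $r=0$. Then (6) says that $\Gamma_1(z)=-r^2F_{0r}$, and (7) says that $\mathcal E(\Psi[1])=\mathcal F(z)$.

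**Proposition 5.**

1. The map $z\mapsto\Gamma(z)/r$ is continuous from $\mathcal H$ to $L^2(dr\,d\omega)$. The functional $\mathcal F$ is continuous and weakly sequentially lower semicontinuous. If $z_n\rightharpoonup z$ and $\mathcal F(z_n)\to\mathcal F(z)$, then $z_n\to z$.
2. If $z\in C^\infty([0,1]\times S^2)$ vanishes at $r=0$ and $\mathcal F(z)+\|\varphi\|_{L^2(B)}^2\le M$, then $\|z\|_{\mathcal H}\le C(M)$.

*Proof.* Put $s=\log r$ and $Z=r^{-1/2}z$, so that $\|z\|_{\mathcal H}\simeq\|Z\|_{H^1(\mathbb R_-\times S^2)}$. Let $\mathcal Dz=(\operatorname{div}a,\operatorname{curl}a,\nabla_\omega\psi)$. Since $[a^b,a_b]=0$ and $j(\psi,\psi)=0$,
$$r^{-1/2}\Gamma(z)=\mathcal DZ+\mathcal B(Z,Z), \tag{9}$$
$$\mathcal B(Z,Z')=e^{s/2}q_1(Z,Z')+e^{-s/2}\int_{-\infty}^se^{s'}q_2(Z,\partial_sZ')\,ds',$$
where $q_1,q_2$ are bounded pointwise bilinear maps. For fixed $\omega$ we have
$$\|\mathcal B(Z,Z')\|_{L^2_s}\lesssim\|Z\|_{H_s^{1/2}}\|Z'\|_{H_s^{1/2}},\qquad\|\mathcal B(Z,Z)\|_{H_s^{1/3}}\lesssim\|Z\|_{L^2_s}\|Z\|_{H^1_s}. \tag{10}$$

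The second bound follows by estimating the $W^{1,1}_s$ norm directly and using $W^{1,1}\subset H^{1/3}$. In the first, the $q_1$ term is handled by $H^{1/2}\subset L^4$. Pairing the other term with $h\in L^2_s$ gives $\int\kappa\,q_2(Z,\partial_sZ')$, where
$$\kappa(s)=e^s\int_s^0e^{-s'/2}h\,ds',\qquad\kappa(0)=0,\qquad\|\kappa\|_{H^1}\lesssim\|h\|_2 .$$
Extend $\kappa$ by zero and $Z,Z'$ evenly. The bound follows because $H^1(\mathbb R)$ functions are multipliers of $H^{1/2}(\mathbb R)$.

Let $\Lambda_s=(1-\partial_s^2)^{1/2}$, defined by even reflection, and $\Lambda_\omega=(1-\Delta_\omega)^{1/2}$, with the Hodge Laplacian. Put $\|Z\|_*=\|\Lambda_s^{1/2}\Lambda_\omega^{1/2}Z\|_2$. From (10) and $H^{1/2}(S^2)\subset L^4$,
$$\|\mathcal B(Z,Z')\|_2\lesssim\|Z\|_*\|Z'\|_*,\qquad\|Z\|_*^2\le\|\Lambda_sZ\|_2\|\Lambda_\omega Z\|_2. \tag{11}$$
Also, by the one-dimensional Hardy inequalities,
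$$\|\Lambda_sZ\|_2\lesssim\|(\partial_ra,r\partial_r\varphi)\|_{L^2(dr\,d\omega)}+\|\varphi\|_{L^2(B)}. \tag{12}$$

(1) Continuity follows from (9) and (11). If $z_n\rightharpoonup z$, then $z_n\to z$ in $L^2(dr\,d\omega)$ by Rellich's theorem, so $\Gamma(z_n)/r\rightharpoonup\Gamma(z)/r$. Hence each term of $\mathcal F$ is lower semicontinuous.

If also $\mathcal F(z_n)\to\mathcal F(z)$, then $\partial_ra_n$, $r\partial_r\varphi_n$ and $\Gamma(z_n)/r$ converge strongly. By (12) and (11), $\|Z_n-Z\|_*\to0$. Now (9) gives $\mathcal DZ_n\to\mathcal DZ$ in $L^2$, and ellipticity gives $z_n\to z$.

(2) All constants below may depend on $M$. We first show that
$$\|Z\|_{L^6_\omega L^2_s}\le\|z/r\|_{L^2_rL^6_\omega}\le C. \tag{13}$$
We split a curvature component into a radial derivative and an integrable error, in the spirit of the trace estimates of [KR].

By (U) and approximation, $a=\gamma\cdot A$ for a smooth $\gamma:\bar B\to G$ and a connection $A$ with $\|A\|_{H^1(B)}\le C$. Since $a_r=0$, we have $\partial_r\gamma=\gamma A_r$. The Euclidean lengths $|A|$ and $|\varphi|$ are bounded in $H^1(B)$. By Hardy's inequality they are bounded in $L^2_rH^1_\omega$, and so in $L^2_rL^{12}_\omega$, with measure $dr\,d\omega$. This proves (13) for $\psi$.

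Put $\alpha=\mathrm{Ad}_\gamma^{-1}\partial_ra$ and $h=\mathrm{Ad}_\gamma^{-1}(\Gamma_1,\Gamma_2)$. The derivatives $\partial_r\Gamma_1-j(\psi,\partial_r\psi)$ and $\partial_r\Gamma_2$ are the covariant divergence and curl of $\partial_ra$. In the gauge $A$ this becomes
$$(\operatorname{div}\alpha,\operatorname{curl}\alpha)=\partial_rh+\mathcal N,$$
$$|\mathcal N|\lesssim r(|A|+|\varphi|)\big(|\Gamma|/r+|\partial_ra|+r|\partial_r\varphi|\big).$$
Thus $\mathcal N/r$ is bounded in $L^1_rL^{3/2}_\omega$. There are no nonzero harmonic 1-forms on $S^2$, so $(\operatorname{div},\operatorname{curl})$ has a left inverse of order $-1$. Applying it gives
$$\alpha=\partial_r\kappa+\nu,\qquad\kappa|_{r=0}=0,\qquad\|\kappa/r\|_{L^2_rL^{12}_\omega}+\|\nu/r\|_{L^1_rL^6_\omega}\le C .$$
Integrating $\partial_ra=\mathrm{Ad}_\gamma\alpha$, we find
$$a(r)=\mathrm{Ad}_\gamma\kappa+\int_0^r\mathrm{Ad}_\gamma\big(\nu-[A_r,\kappa]\big)dr'.$$
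So $\|a(r)\|_{L^6_\omega}\le\|\kappa(r)\|_{L^6_\omega}+Cr$, which proves (13).

By (10), (12) and (13), $\mathcal B(Z,Z)$ is bounded in $L^{3/2}_\omega H^{1/3}_s\subset H^{-1/3}_\omega H^{1/3}_s$. Split the joint spectrum into the regions $\Lambda_\omega\le2\Lambda_s$ and $\Lambda_\omega>2\Lambda_s$. In the second region the spectral coefficients satisfy
$$\Lambda_s^{1/2}\Lambda_\omega^{1/2}|Z|\lesssim(\Lambda_s/\Lambda_\omega)^{1/2}|\mathcal DZ| .$$
Hence, by (9),
$$\|Z\|_*\lesssim\|\Lambda_sZ\|_2+\|r^{-1/2}\Gamma\|_{L^2(ds\,d\omega)}+\|\Lambda_s^{1/3}\Lambda_\omega^{-1/3}\mathcal B(Z,Z)\|_2\le C .$$
Finally, (11) and (9) bound $\mathcal DZ$ in $L^2$. With (12), this proves the claim. ∎

## 5. Limits and gluing at the cone

We use the scale-invariant trace inequality
$$r^{1/2}\|f(r\,\cdot)\|_{H^{1/2}(S^2)}\lesssim\|f\|_{L^6(B_r)}+\|\nabla f\|_{L^2(B_r)}. \tag{14}$$
Harmonic extension is a uniformly bounded right inverse of this trace. By (14), characteristic data lie in $L^4(B)$.

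A gauge transformation between solutions on $K$ has $\partial g\in\mathcal Y$ and is continuous on $\bar K$. By mollification, pullback commutes with such transformations.

**Lemma 6.** Let $\beta_n\to1$. Let $\Psi_n$ be smooth solutions near the closed region between $\Sigma_{\beta_n}$ and $t=1$, with $\mathcal E(\Psi_n[1])$ bounded. Suppose their pullbacks to $\Sigma_{\beta_n}$ are gauge equivalent to $z_n$, and $z_n\rightharpoonup z$ in $\mathcal H$.

Then there is a solution $\Psi$ on $K$ with characteristic data $z$ which is gauge equivalent to the restriction of a global energy solution. Along a subsequence, $\Psi_n\rightsquigarrow\Psi$ on $K$, and $g_n\cdot\Psi_n[1]\rightharpoonup\Psi[1]$ for some $g_n\in\mathcal G$.

*Proof.* By (8) and Lemmas 3 and 2, we may extend the $\Psi_n$ and change gauge so that a subsequence converges to a global energy solution $\Psi^0$.

The pullbacks to $\Sigma_{\beta_n}$ are bounded in $L^4(B)$ by (14). They converge weakly to the pullback $\bar\Psi^0$ to the cone. This is because the slice-wise trace is linear and bounded, and traces of $H^1$ functions on spheres depend $\frac12$-Hölder continuously on $r>0$ in $L^2(S^2)$. By (G), $z=\gamma\cdot\bar\Psi^0$ for some $\gamma\in W^{1,4}(B;G)$.

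It remains to extend $\gamma$ from the cone to $K$. From $d\gamma=\gamma\bar A^0-a\gamma$ and (14), $\gamma(r\,\cdot)$ is bounded in $W^{1,4}(S^2)$. Functions in this space are multipliers of $H^{1/2}(S^2)$, so the same identity gives
$$r^{1/2}\|(\nabla\gamma)(r\,\cdot)\|_{H^{1/2}(S^2)}\le C\quad\text{for a.e. }r. \tag{15}$$

Let $\mathcal Pf(t,\cdot)$ be the harmonic extension of $f|_{\partial B_t}$ to $B_t$. If $f$ satisfies (15), then $\nabla_x\mathcal Pf\in\mathcal Y$ by elliptic regularity and scaling. Also $(\partial_t+t^{-1}x\cdot\nabla)\mathcal Pf=\mathcal P\partial_rf\in\mathcal Y$. Choose a smooth matrix-valued $\tilde\gamma(x)$ uniformly close to $\gamma$, and set
$$g=\Pi\big(\tilde\gamma+\mathcal P(\gamma-\tilde\gamma)\big).$$
This is well defined by the maximum principle. It satisfies $\partial g\in\mathcal Y$ and equals $\gamma$ on the cone. Take $\Psi=g\cdot\Psi^0$. ∎

**Proposition 7.** Let $\Psi,\Psi'$ be solutions on $K$ with the same characteristic data $z\in\mathcal H$. Suppose $\Psi=g\cdot\Psi^0$ on $K$, where $\Psi^0$ is a global energy solution. Then $\Psi$ and $\Psi'$ are related by a gauge transformation equal to the identity on the cone.

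*Proof.* We show that the two solutions produce the same boundary terms in the weak formulation. Let $\zeta$ be a $\mathfrak g$-valued 1-form and $\eta$ a $V$-valued function, both smooth on $\bar K$ and vanishing near $t=1$. Put
$$\ell_\Psi(\zeta,\eta)=\int_K\langle F^{\mu\nu},D_\mu\zeta_\nu\rangle+\langle D^\nu\phi,\zeta_\nu\phi+D_\nu\eta\rangle+\lambda|\phi|^2\langle\phi,\eta\rangle .$$
We claim that $\ell_{\Psi'}=\ell_\Psi$.

Let $L=\partial_t+\partial_r$, $\rho=F_{0r}$ and $\alpha_b=F_{Lb}$. Let $\chi_\epsilon(u)$ vanish for $u\le\epsilon/2$ and equal 1 for $u\ge\epsilon$, with $|\chi_\epsilon'|\lesssim1/\epsilon$. Write $[\![f]\!]=\lim_{\epsilon\to0}\int_K\chi_\epsilon'f$, and let $\delta$ denote a primed quantity minus the unprimed one. Testing the equations with $\chi_\epsilon(\zeta,\eta)$ gives
$$\ell_{\Psi'}-\ell_\Psi=[\![\langle\delta\rho,\zeta_L\rangle+\langle\delta\alpha_b,\zeta_b\rangle+\langle\delta(D_L\phi),\eta\rangle]\!]. \tag{16}$$

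*Tangential terms.* Put $w_{\tan}=(\delta A_L,\delta A_b,\delta\phi)$, regarding angular components as Cartesian vectors. This function is bounded in $H^1_0(B_t)$, uniformly in $t$. Hardy's inequality gives $w_{\tan}/u\in L^2(K)$. Radial integration from $\partial B_t$ gives $\|w_{\tan}(t,r\,\cdot)\|_{L^2(S^2)}\lesssim(u/rt)^{1/2}$. Consequently
$$\int_K|\chi_\epsilon'|\,|w_{\tan}|\,(|h|+r^{-2})\to0\qquad\text{for every }h\in L^2(K). \tag{17}$$
For the $r^{-2}$ term we used that $\int_0^1(u/(r(r+u)))^{1/2}dr\to0$ as $u\to0$. The same statement holds with $A_L$ or $A_L'$ in place of $w_{\tan}$, because $a_r=0$.

With $e_b$ the angular frame,
$$\delta\alpha_b=r^{-1}L(r\,\delta A_b)-e_b(\delta A_L)+[A'_L,\delta A_b]+[\delta A_L,A_b],$$
$$\delta(D_L\phi)=L\delta\phi+A_L'\delta\phi+\delta A_L\,\phi .$$
Both $L$ and $e_b$ annihilate $\chi'_\epsilon$. Integration by parts and (17) therefore show that
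$$[\![\langle\delta\alpha,Y\rangle]\!]=0,\qquad[\![\langle\delta(D_L\phi),Y\rangle]\!]=0 \tag{18}$$
whenever $Y$ vanishes near $t=1$ and
$$|\partial Y|+\big(r^{-1}+|\Psi|+|\Psi'|\big)|Y|\lesssim r^{-2}+h\quad\text{for some }h\in L^2(K). \tag{19}$$
A cutoff near $r=0$ produces no boundary term, by dominated convergence. This disposes of the last two terms of (16).

*The normal term.* Solve $L\xi=\zeta_L$ with $\xi=0$ near $t=1$. Then $\xi$ is smooth in $(t,r,\omega)$, so $|\partial^k\xi|\lesssim r^{-k}$. The 1-form $\xi\,d\chi_\epsilon$ lies in $H^1\cap L^\infty$ and has compact support in $K$, so it is an admissible test function. It gives, for each of the two solutions,
$$\int_K\chi_\epsilon'\big(\langle\rho,D_L\xi\rangle+\langle\alpha_b,D_b\xi\rangle-\langle D_L\phi,\xi\phi\rangle\big)=0 .$$
Subtract the two identities. Terms containing an undifferentiated factor $A_L$, $A_L'$ or $w_{\tan}$ multiplied by $U$ or $U'$ tend to zero by (17). What remains is
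$$[\![\langle\delta\rho,L\xi\rangle+\langle\delta\alpha_b,D_b\xi\rangle-\langle\delta(D_L\phi),\xi\phi\rangle]\!]=0 .$$
Both $D_b\xi$ and $\xi\phi$ satisfy (19), since $\partial(A_x,\phi)$, $\Psi/r$ and $|\Psi|^2$ lie in $L^2(K)$, and likewise for $\Psi'$. By (18), $[\![\langle\delta\rho,\zeta_L\rangle]\!]=0$. This proves the claim. By density, it extends to test functions in $W^{1,6}(K)$ vanishing near $t=1$.

*Gluing.* On $\{t<1\}$ define $\Psi''=g^{-1}\cdot\Psi'$ in $K$ and $\Psi''=\Psi^0$ outside $K$. By (17), $d\chi_\epsilon\wedge(\Psi''-\Psi^0)\to0$ in $L^1$. So $d\Psi''$ has no singular part on the cone, and $U''\in L^\infty L^2$ locally. The claim, applied to test functions transformed by $g$, shows that $\Psi''$ is a weak solution.

It equals $\Psi^0$ for $t<0$. By Theorem C, $\Psi''=g''\cdot\Psi^0$, and the ODE for $g''$ shows that $g''=I$ outside $K$. Hence $\Psi'=(gg''g^{-1})\cdot\Psi$, as required. ∎

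## 6. Proof of Theorem A

**Existence and uniqueness.** We approximate the characteristic problem by spacelike ones, following the idea of [Hö].

First let $z$ be smooth near $\bar B$ and zero near the origin, and let $\beta<1$. On $\Sigma_\beta$, prescribe temporal-gauge data with pullback $z$ and
$$F_{0r}=-\frac{\Gamma_1(z)}{r^2},\qquad F_{0b}=F_{rb}=\frac{\partial_ra_b}{(1+\beta)r},\qquad D_0\phi=D_r\phi=\frac{\partial_r\varphi}{1+\beta}.$$
These values are compatible with the pullback and satisfy (6). They vanish near the tip, where we take the solution to be zero. By (S), there is a smooth solution near $\Sigma_\beta$.

Suppose it has been continued up to a slice $t=t_1$. Lemma 3(2), rescaled, continues it through the domain of dependence of that slice. Together with the fixed neighborhood of $\Sigma_\beta$, this covers the region above $\Sigma_\beta$ up to time $t_1+c$, with $c>0$ independent of $t_1$. So the solution reaches $t=1$. By (7),
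$$\mathcal E(\Psi[1])\le\tfrac2{1+\beta}\mathcal F(z).$$

Such $z$ are dense in $\mathcal H$, as is clear in the variable $s=\log r$. For general $z$, take $z_n\to z$ of this form and $\beta_n\uparrow1$. Lemma 6 gives a solution $\Psi_z$, and lower semicontinuity gives
$$\mathcal E(\Psi_z[1])\le\mathcal F(z). \tag{20}$$
Proposition 7 gives uniqueness. This proves part 1, and shows that the map $\mathcal H/G\to\mathcal C/\mathcal G$ is well defined.

**Surjectivity.** Call $(z,\mathbf d)$ a *smooth pair* if some smooth solution near $\bar K$ has Cauchy data $\mathbf d$ at $t=1$, and $z$ is obtained from its pullback by parallel transport of a frame at the vertex.

Let $\mathbf d\in\mathcal C$, and let $(z_n,\mathbf d_n)$ be any smooth pairs with $\mathbf d_n\to\mathbf d$. They exist by Lemma 3. Since $\mathcal F(z_n)=\mathcal E(\mathbf d_n)$, estimate (8) and Proposition 5(2) bound $z_n$ in $\mathcal H$. Pass to a subsequence with $z_n\rightharpoonup z$. By Lemma 6 and (G), $\Psi_z[1]$ is gauge equivalent to $\mathbf d$. Moreover, by (20),
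$$\mathcal E(\mathbf d)\le\mathcal F(z)\le\lim\mathcal F(z_n)=\mathcal E(\mathbf d).$$
So equality holds, and $z_n\to z$ strongly by Proposition 5(1).

**Injectivity and part 2.** By Theorem C with time reversed, solutions on $K$ with equivalent data at $t=1$ are equivalent. Hence every solution on $K$ is equivalent to some $\Psi_z$.

If $\Psi_{z'}=g\cdot\Psi_z$, the restriction $\gamma$ of $g$ to the cone satisfies $\partial_r\gamma=0$. It is continuous at the vertex, so it is constant. This proves part 2 and injectivity. It follows that the energy identity holds for all $z$, and that

$$\text{every corresponding pair }(z,\mathbf d)\text{ is a strong limit of smooth pairs.} \tag{21}$$

**Continuity.** Let $(z_n,\mathbf d_n)$ and $(z,\mathbf d)$ be corresponding pairs. By (21), choose smooth pairs $(z_n',\mathbf d_n')$ within $1/n$ of $(z_n,\mathbf d_n)$. It suffices to argue along subsequences.

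If $\mathbf d_n\to\mathbf d$, the surjectivity argument gives $z_n'\to z$ modulo $G$, and so $z_n\to z$ modulo $G$.

Conversely, let $z_n\to z$. By (U), (8) and (21), we may choose the representatives $\mathbf d_n$ bounded. By Lemma 6, after gauge transformations, $\mathbf d_n'\rightharpoonup\mathbf d$. The energies converge, so the fields $U_n$ on this slice converge strongly in $L^2$. In particular the spatial connections satisfy $dA_n\to dA$ in $L^2$.

Put $\xi_n=\mathcal R(A_n-A)$, so that $\xi_n\rightharpoonup0$ in $H^2$. By the compact embeddings of $H^2$ in $L^\infty$ and $W^{1,4}$,
$$e^{\xi_n}\cdot A_n=A_n-d\xi_n+o(1)=A+\mathcal Rd(A_n-A)+o(1)\to A\quad\text{in }H^1 .$$
The other components then converge strongly as well. The total gauge transformations are bounded in $H^2$ by (G), so they also take $\mathbf d_n$ to a sequence converging to $\mathbf d$. ∎

## 7. Proof of Theorem B

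On the Einstein cylinder $\mathbb R\times S^3$, system (1) acquires a unit mass term. The stress tensor satisfies the dominant energy condition, and time translation gives a conserved current. The energy of this current on $t=0$ is $\mathcal E_c$.

On null infinity the polar angle of $S^3$ is $\frac\pi2-\arctan u$, and the rescaled scalar field is $\langle u\rangle\psi$. The computation leading to (7) shows that the flux through $\{u\ge u_0\}$ is the corresponding part $\mathcal F^+_{u_0}(z)$ of the integral $\mathcal F^+(z)$.

In frame $\tau$, the conformal factor relative to the cylinder is smooth and positive near $\bar K$. The Einstein energy $\mathcal E_\tau(\mathbf d)$ of the top slice is therefore comparable to $\int_B(e+|\phi|^2)$. It is continuous and weakly lower semicontinuous. For corresponding $z_\tau$ and $\mathbf d$,
$$\mathcal E_\tau(\mathbf d)=\mathcal F^+_{\tau+1/2}(z). \tag{22}$$
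For smooth pairs this is the divergence theorem. The general case follows from (21) and Proposition 5(1).

**Change of frame.** Let $\tau'<\tau$. The map from frame $\tau$ to frame $\tau'$ acts on each null coordinate $p=t\pm r$ by $p\mapsto p/(1+(\tau-\tau')p)$. It is a conformal diffeomorphism near $\bar K$, maps $\bar K$ into itself, and preserves the generators of the cone.

Approximate $\Psi_{z_{\tau'}}$ by smooth pairs, and apply Lemma 6 in both frames. It follows that its restriction to $O_\tau$, written in frame $\tau$, is equivalent to $\Psi_{z_\tau}$.

**From radiation fields to solutions.** Let $z\in\mathcal H^+$. By (21), there are solutions $\Psi_n$, smooth near $\bar K$ in frame $-n$, whose radiation fields $z_n$ converge to $z$ in each of the seminorms defining $\mathcal H^+$.

In any fixed frame, their energies are bounded by (7), and their scalar fields are bounded in $L^2$ by (8). The sets $O_\tau$ exhaust $\mathbb R^{1+3}$ as $\tau\to-\infty$. So Lemma 2 gives a subsequence with $\Psi_n\rightsquigarrow\Psi$, where $\Psi$ is a global energy solution. By Lemma 6 and Theorem A, $\Psi$ has radiation field $z$.

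Two solutions with radiation field $z$ are equivalent on each $O_\tau$. By (G), a subsequence of these equivalences converges to a global one.

Fix $R$. For large $n$, apply the divergence theorem to $\Psi_n$ in the causal future of $\{0\}\times B_R$. It bounds the Einstein energy on that ball by $\mathcal F^+_{-R}(z_n)$. Letting $n\to\infty$ and then $R\to\infty$ gives
$$\mathcal E_c\le\mathcal F^+(z). \tag{23}$$

**From Cauchy data to radiation fields.** Suppose $\mathcal E_c<\infty$. By Lemma 3, there are global smooth solutions $\Psi_n$ whose data on $B_n$ are within $1/n$ of the given data, with Einstein energy on $B_n$ at most $\mathcal E_c+1/n$. By Lemma 2, a subsequence satisfies $\Psi_n\rightsquigarrow\Psi$, a global energy solution. By (G), a time-independent gauge transformation makes its data the given ones. Theorem C gives uniqueness.

Fix $\tau$. The local $L^1$ bound in Lemma 2 is conformally invariant, so the lemma also applies in frame $\tau$, on the whole open cone $\{|x|<t\}$. It yields an energy solution $\tilde\Psi$ equivalent to the transform of $\Psi$.

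For $r<1$, the ball $\{1\}\times\bar B_r$ in this frame is a compact piece of a spacelike hyperboloid in the original coordinates. For large $n$ it lies in the domain of dependence of $\{0\}\times B_n$, so the Einstein energy of $\Psi_n$ on it is at most $\mathcal E_c+1/n$. By lower semicontinuity, the data $\tilde\Psi[1]\in H^1_{loc}\times L^2_{loc}(B)$ have Einstein energy at most $\mathcal E_c$.

Apply (U) on $B_r$, with constants uniform for $\frac12\le r<1$, and let $r\uparrow1$ using (G). This shows that $\tilde\Psi[1]$ is equivalent to some $\mathbf d\in\mathcal C$. By Theorems A and C, $\tilde\Psi|_K$ is equivalent to $\Psi_{z_\tau}$ for some $z_\tau\in\mathcal H$, unique up to $G$.

By the change-of-frame statement, the $z_\tau$ with $\tau=-1,-2,\dots$ agree on their overlaps after successive constant rotations. They define a radiation field $z\in\mathcal H^+$. It is unique up to $G$, by Theorem A(2) and compactness of $G$.

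By (22), $\mathcal F^+_{\tau+1/2}(z)\le\mathcal E_c$ for every $\tau$. Together with (23), this gives $\mathcal E_c=\mathcal F^+(z)$. When $\mathcal E_c=\infty$, the identity follows from (23) alone.

Thus data with $\mathcal E_c<\infty$, modulo gauge, correspond bijectively to $\{z\in\mathcal H^+:\mathcal F^+(z)<\infty\}/G$. The same holds in the past by time reflection. Composing the two bijections gives $\mathcal S$. ∎

## References

[B] J. Baez, Scattering for the Yang–Mills equations, *Trans. Amer. Math. Soc.* 315 (1989).

[BSZ] J. Baez, I. Segal, Z. Zhou, The global Goursat problem and scattering for nonlinear wave equations, *J. Funct. Anal.* 93 (1990).

[CM] M. Costabel, A. McIntosh, On Bogovskiĭ and regularized Poincaré integral operators for de Rham complexes on Lipschitz domains, *Math. Z.* 265 (2010).

[DMWY] W. Dai, H. Mei, D. Wei, S. Yang, The Maxwell–Klein–Gordon equation with scattering data, arXiv:2302.08732.

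[DY] W. Dai, S. Yang, Characteristic initial value problem for nonlinear wave equation with singular initial data, arXiv:2401.17662.

[EM] D. Eardley, V. Moncrief, The global existence of Yang–Mills–Higgs fields in 4-dimensional Minkowski space I, II, *Comm. Math. Phys.* 83 (1982).

[He] L. He, Scattering from infinity of the Maxwell Klein Gordon equations in Lorenz gauge, arXiv:2012.10543.

[Hö] L. Hörmander, A remark on the characteristic Cauchy problem, *J. Funct. Anal.* 93 (1990).

[JMR] J.-L. Joly, G. Métivier, J. Rauch, Global solutions to Maxwell equations in a ferromagnetic medium, *Ann. Henri Poincaré* 1 (2000).

[Ke] M. Keel, Global existence for critical power Yang–Mills–Higgs equations in $\mathbb R^{3+1}$, *Comm. Partial Differential Equations* 22 (1997).

[KM] S. Klainerman, M. Machedon, Finite energy solutions of the Yang–Mills equations in $\mathbb R^{3+1}$, *Ann. of Math.* 142 (1995).

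[KR] S. Klainerman, I. Rodnianski, Sharp trace theorems for null hypersurfaces on Einstein metrics with finite curvature flux, *Geom. Funct. Anal.* 16 (2006).

[MaN] L. Mason, J.-P. Nicolas, Conformal scattering and the Goursat problem, *J. Hyperbolic Differ. Equ.* 1 (2004).

[MN] N. Masmoudi, K. Nakanishi, Uniqueness of finite energy solutions for Maxwell–Dirac and Maxwell–Klein–Gordon equations, *Comm. Math. Phys.* 243 (2003).

[NT] J.-P. Nicolas, G. Taujanskas, Global finite energy solutions of the Maxwell-scalar field system on the Einstein cylinder, arXiv:2507.16750.

[R] A. Rendall, Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations, *Proc. Roy. Soc. London A* 427 (1990).

[T] A. Tesfahun, Local well-posedness of Yang–Mills equations in Lorenz gauge below the energy norm, arXiv:1408.5363.

[U] K. Uhlenbeck, Connections with $L^p$ bounds on curvature, *Comm. Math. Phys.* 83 (1982).

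[W] K. Wehrheim, *Uhlenbeck Compactness*, European Mathematical Society, 2004.
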